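# The decomposition theorem for excellent schemes of equal characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the decomposition theorem for proper morphisms, and the relative hard Lefschetz theorem for projective morphisms, between arbitrary excellent schemes over a field. The source may be singular and the characteristic may be positive. In mixed characteristic we prove both theorems for projective morphisms with unramified regular source. We also reduce the general mixed characteristic case to schemes of finite type over $\mathbf Z_{(p)}^{\rm sh}$.

## 1. Introduction

Fix a prime $\ell$. All schemes are Noetherian, separated, excellent and finite-dimensional, with $\ell$ invertible. Write $D(X)=D^b_c(X,\mathbf Q_\ell)$. Functors are derived. The symbols $H^m$ and $\tau$ refer to the **perverse** t-structure attached to a dimension function (§2). "Projective" means proper with a relatively ample line bundle.

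Call a complex *decomposed* if it is a finite direct sum of shifts of intersection complexes $\mathrm{IC}(Z,\mathcal L)$. Here $Z$ is an integral closed subscheme and $\mathcal L$ is lisse on a regular dense open subset of $Z$.

Gabber's work provides perverse sheaves on excellent schemes [Ga, Fa, ILO]. So one can ask whether the decomposition theorem holds for them: is $f_*\mathrm{IC}_X$ decomposed for every proper $f:X\to Y$?

### Previous results

* Beilinson, Bernstein, Deligne and Gabber proved the decomposition theorem and relative hard Lefschetz for algebraic varieties [BBDG].
* Over an equicharacteristic discrete valuation ring, the closely related weight-monodromy theorem is due to Deligne [De2] and, in general, to Ito [It], who used Néron desingularization.
* Bondarko obtained a motivic decomposition theorem, conditional on standard motivic conjectures [Bo2].
* Bhatt and Hansen conjectured the analogue for projective morphisms of rigid spaces in characteristic zero [BH, Conjecture 4.17]. Yang recently proved it over finite extensions of $\mathbf Q_p$ [Ya]. He treats smooth sources by Popescu approximation and transversal hypersurface cuts, and then uses resolution of singularities.

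To my knowledge, the question has remained open for general excellent schemes, for example over $\mathbf F_p[[x_1,\dots,x_n]]$. In that setting one cannot appeal to resolutions or to regular alterations.

### New results

Let $\mathcal G(X)$ be the class of direct summands of finite direct sums of complexes $g_*\mathrm{IC}_W(n)[m]$, with $g:W\to X$ proper and $W$ integral. It contains $\mathrm{IC}_X$ when $X$ is integral.

**Theorem A.** *Let $Y$ be an excellent scheme over a field, with a dimension function. Let $f:X\to Y$ be proper and let $K\in\mathcal G(X)$.*

1. *The complex $f_*K$ is decomposed.*
2. *Suppose $K$ is perverse and $\eta$ is the first Chern class of an $f$-ample line bundle. Then for all $i\ge0$,*
$$\eta^i:H^{-i}(f_*K)\xrightarrow{\ \sim\ }H^i(f_*K)(i).$$

No finiteness over the field is assumed. For $K=\mathrm{IC}_X$ the dimension function is no restriction, since the irreducible scheme $f(X)$ always has one [ILO, XIV, 2.2.2]. The lisse sheaves in (1) need not be semisimple, as the Tate curve over $\mathbf C((t))$ shows.

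**Theorem B.** *Let $Y$ be any excellent scheme with a dimension function, and let $f:X\to Y$ be projective. Suppose that $X$ is connected, regular and flat over $\mathbf Z$, and that $X\otimes\mathbf F_p$ is regular for every $p$. Then (1) and (2) hold for $K=\mathrm{IC}_X$.*

**Theorem C.** *Let $p\ne\ell$. If (1) and (2) hold whenever $Y$ is of finite type over $\mathbf Z_{(p)}^{\rm sh}$, then they hold for every excellent $\mathbf Z_{(p)}$-scheme $Y$ with a dimension function.*

We do not prove the hypothesis of Theorem C. It contains the local invariant cycle conjecture in mixed characteristic. Theorems A and B are unconditional, and they give a local invariant cycle theorem over bases of any dimension (§7).

### Method

The starting idea is taken from Murayama's work on associated primes of local cohomology [Mu]. One writes a regular excellent scheme $T$ as a limit of smooth schemes $T_0$ by Néron–Popescu desingularization. One then imports a theorem about varieties by comparing perverse sheaves along the maps $\varphi:T\to T_0$.

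The difficulty is that $\varphi$ need not be flat, and $\varphi^*$ preserves neither perversity nor intersection complexes. We use only that $\varphi^*$ is left t-exact, so that its dual $\varphi^\natural$ is right t-exact. For the realization $K$ of a pure motive on $T$, we factor the identity as
$$K\to\varphi^*N\to\varphi^\natural N\to K,$$
where $N$ satisfies the classical theorems on $T_0$. This factorization forces $K$ to satisfy them too.

Motives are used because they descend along limits of schemes, whereas $\ell$-adic complexes in general do not. Pure motives on $T$ are supplied by Bondarko's gluing construction [Bo1, §2.3], which takes the place of resolution.

## 2. Perverse sheaves

A dimension function $\delta$ is an integer-valued function that drops by one under immediate specializations. It defines a bounded perverse t-structure [Ga, Fa]. On a connected regular scheme with generic point $\xi$, the complex $\mathcal L[\delta(\xi)]$ is perverse for every lisse $\mathcal L$.

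If $f:X\to Y$ is of finite type, $X$ carries the induced function
$$\delta(x)=\delta(f(x))+\operatorname{trdeg}\kappa(x)/\kappa(f(x)).$$
This is the convention in Theorems A–C. On a connected scheme two dimension functions differ by a constant, and adding a constant does not affect the theorems.

We use the following results of Gabber.

**(S1)** The six operations preserve constructibility for morphisms of finite type, and absolute purity holds. On a regular scheme, $K^\vee=R\mathcal Hom(K,\mathbf Q_\ell)$ satisfies $K^{\vee\vee}=K$ [ILO, XIII, XVI, XVII].

**(S2)** If $j$ is an affine open immersion, then $j_*$ is t-exact [ILO, XV].

**(S3)** Let $h:Y'\to Y$ be a regular morphism. Then $h^*$ commutes with direct images under morphisms of finite type, and hence with $i^!$ for immersions $i$. The formula
$$\delta'(y')=\delta(h(y'))-\dim\mathcal O_{h^{-1}(h(y')),y'}$$
defines a dimension function, compatibly with finite type base change [ILO, XIV, §2.5].

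In (S3), the preimage of a regular stratum is regular, and its generic points have the same value of the dimension function as the generic point of the stratum. Hence $h^*$ is t-exact and commutes with intermediate extensions. Compare [Fa, Théorème 6.1] and [Mu, §3].

On a regular scheme, the *codimension normalization* is $\delta(x)=-\dim\mathcal O_x$. In it, lisse sheaves are perverse, and $(-)^\vee$ exchanges $D^{\le0}$ and $D^{\ge0}$.

Say that $K$ *splits* if $K\cong\bigoplus_m H^m(K)[-m]$. Splittings will always be chosen to induce the identity on perverse cohomology. *Deligne's criterion* [De1] says that $K$ splits if, for some $c$, a map $\eta:K\to K(1)[2]$ induces isomorphisms $\eta^i:H^{c-i}K\to H^{c+i}K(i)$ for all $i\geq 0$.

For a perverse sheaf $P$ and a closed immersion $i:Z\to X$, put
$$P_Z=i_*H^0(i^!P),\qquad P^Z=i_*H^0(i^*P).$$
These are the largest subobject and the largest quotient of $P$ supported on $Z$. The next lemma is standard; see also [Ya, §2.1].

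**Lemma 2.1.**

(a) *A perverse sheaf $P$ is decomposed if and only if $P_Z\to P^Z$ is an isomorphism for every closed $Z$.*

(b) *Direct summands of decomposed complexes are decomposed.*

(c) *If $K$ is decomposed and $j$ is an open immersion, then $j_{!*}j^*H^m(K)[-m]$ is a direct summand of $K$.*

*Proof.* For $P=\mathrm{IC}(Z',\mathcal L)$, both $P_Z$ and $P^Z$ equal $P$ if $Z'\subset Z$, and both vanish otherwise. This gives (c) and the "only if" part of (a).

Conversely, choose a regular dense open subset $U$ of the support of $P$, on each component of which $P$ is a shifted lisse sheaf. Let $Z$ be its complement in the support. The hypothesis gives $P=P_Z\oplus P'$, where $P'$ has no nonzero subobject or quotient supported on $Z$. So $P'$ is the intermediate extension of $P|_U$. The summand $P_Z$ inherits the hypothesis, and Noetherian induction finishes (a).

A complex $K$ splits exactly when all the connecting maps $\tau_{>m}K\to(\tau_{\le m}K)[1]$ vanish. This condition and the condition in (a) both pass to summands, which proves (b). ∎

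From now on $B$ denotes one of
$$\operatorname{Spec}\overline{\mathbf Q},\qquad\operatorname{Spec}\overline{\mathbf F}_p,\qquad\operatorname{Spec}\mathbf Z_{(p)}^{\rm sh}.$$

**Lemma 2.2.** *Let $T\to B$ be a regular morphism, let $T_0$ be smooth over $B$, and let $\varphi:T\to T_0$ be any $B$-morphism. In the codimension normalizations, $\varphi^*$ is left t-exact.*

*Proof.* Factor $\varphi$ through its graph as $T\to T\times_BT_0\to T_0$. The second map is regular, so pullback along it is t-exact. The first is a closed immersion of regular schemes. Locally it is a composite of inclusions of regular principal divisors, so it suffices to treat one such inclusion $i:Z\to T'$, with complement $j$.

Let $P$ be perverse on $T'$. By (S2) and duality, $j_!j^*P$ is perverse. The triangle $j_!j^*P\to P\to i_*i^*P$ then puts $i_*i^*P$ in perverse degrees $-1$ and $0$. In the codimension normalization of $Z$, this means that $i^*P$ lies in degrees $0$ and $1$. ∎

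## 3. Pure motives

Let $\mathrm{DM}(X)$ be the category of constructible Beilinson motives, or equivalently of constructible $h$-motives with rational coefficients. Its unit is $\mathbf 1_X$. We use four published results.

**(M1)** These categories have the six operations for morphisms of finite type, localization triangles, and absolute purity. They have pullbacks along arbitrary morphisms, and these commute with $\otimes$ and $f_!$. They are *continuous*: if $X=\lim X_\lambda$ is a cofiltered limit with affine transition maps, then $\mathrm{DM}(X)$ is the 2-colimit of the $\mathrm{DM}(X_\lambda)$. See [CD1, §§14–15], summarized in [Bo1, §1.1].

**(M2)** On a regular scheme, $M^\vee=\mathcal Hom(M,\mathbf 1)$ satisfies $M^{\vee\vee}=M$ [Ci, Theorem 2.3.2].

**(M3)** There is an exact symmetric monoidal realization $\rho:\mathrm{DM}(X)\to D(X)$. It commutes with arbitrary pullbacks and with the six operations [CD2, §7.2, Theorem 7.2.24].

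**(M4)** Let $X$ be of finite type over a field or an excellent discrete valuation ring. Then $\mathrm{DM}(X)$ has a bounded weight structure [He, §3], [Bo1, §2]. Its heart consists of the summands of finite sums of objects $g_*\mathbf 1_W(n)[2n]$, with $g:W\to X$ projective and $W$ regular. The functors $f^*,f_!$ preserve weights $\le0$, and $f_*,f^!$ preserve weights $\ge0$.

In our convention, $[1]$ raises weights by one. There are no nonzero maps from weights $\le a$ to weights $\ge a+1$. Every $M$ fits in a triangle $M'\to M\to M''$ with $M'$ of weights $\le a$ and $M''$ of weights $\ge a+1$.

For arbitrary $X$, let $\mathrm{DM}_{\le0}(X)$ be the smallest class that is closed under extensions and summands and contains
$$h_!\mathbf 1_U(n)[2n-m]\qquad(h:U\to X\text{ of finite type},\ n\in\mathbf Z,\ m\ge0).$$
It is stable under pullbacks, under $f_!$, and under $(n)[2n]$. When (M4) applies, it is exactly the class of objects of weights $\le0$. Indeed, its generators have weights $\le0$, and the reverse inclusion follows from boundedness and the description of the heart.

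This class is also continuous. If $X=\lim X_\lambda$ as in (M1), and an object on $X_\lambda$ pulls back into $\mathrm{DM}_{\le0}(X)$, then it pulls back into $\mathrm{DM}_{\le0}(X_\mu)$ for some $\mu$. This holds because membership is witnessed by finitely many generators, triangles and retractions, all of which descend.

**Definition.** A motive $M$ on a regular scheme $T$ is *pure* if both $M$ and $M^\vee$ lie in $\mathrm{DM}_{\le0}(T)$.

The unit is pure. Suppose $h$ is smooth and proper of relative dimension $d$, or is a closed immersion of regular schemes of codimension $-d$. Then
$$(h_*M)^\vee\cong h_*(M^\vee)(d)[2d],\tag{3.1}$$
so $h_*$ preserves purity.

**Lemma 3.1.** *Let $T$ be regular and let $V\subset T$ be open. Every pure motive $M$ on $V$ extends to a pure motive on $T$.*

*Proof.* By Noetherian induction it suffices to extend $M$ to a strictly larger open set. Let $z$ be a generic point of $T\setminus V$. Let $Z$ be a connected regular open neighbourhood of $z$ in the reduced scheme $T\setminus V$. We replace $T$ by the open set $V\cup Z$, and we are free to shrink $Z$. Let $j:V\to T$ and $i:Z\to T$ be the inclusions, and put $E=i^*j_*M$.

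Over the field $\kappa(z)$, choose a triangle $E'_z\to E_z\to E''_z$ with $E'_z$ of weights $\le0$ and $E''_z$ of weights $\ge1$. Duality preserves the heart in (M4), by absolute purity. So $(E''_z)^\vee$ has weights $\le-1$.

Duality commutes with restriction to open subsets of $Z$, and hence, by continuity, with restriction to $z$. After shrinking $Z$, we therefore obtain a triangle $E'\to E\to E''$ with
$$E'\in\mathrm{DM}_{\le0}(Z),\qquad (E'')^{\vee}[1]\in\mathrm{DM}_{\le0}(Z).$$

Define $\widetilde M$ by the triangle $\widetilde M\to j_*M\to i_*E''$. Then $j^*\widetilde M\cong M$ and $i^*\widetilde M\cong E'$. The localization triangle $j_!M\to\widetilde M\to i_*E'$ shows that $\widetilde M\in\mathrm{DM}_{\le0}(T)$.

By (M2), $(j_*M)^\vee\cong j_!(M^\vee)$. Let $c$ be the codimension of $Z$. Dualizing the defining triangle and using (3.1) gives a triangle
$$j_!(M^\vee)\to\widetilde M^\vee\to i_*\bigl((E'')^{\vee}[1]\bigr)(-c)[-2c].$$
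Hence $\widetilde M^\vee\in\mathrm{DM}_{\le0}(T)$ as well. ∎

## 4. The transfer argument

In this section we use codimension normalizations.

Let $S$ be a local scheme with a regular morphism $S\to B$. Let $T$ be a product of projective spaces over $S$, possibly $S$ itself. Let $\pi:T\to S$ be the projection, $r$ its relative dimension, and $\eta=c_1(\mathcal O(1,\dots,1))$. Call a perverse sheaf $P$ on $T$ *Lefschetz* if
$$\eta^i:H^{r-i}(\pi_*P)\to H^{r+i}(\pi_*P)(i)$$
is an isomorphism for all $i\ge0$. This is relative hard Lefschetz in the present normalization.

A *model* is a $B$-morphism $\psi:S\to S_0$ with $S_0$ affine and smooth over $B$. Let $\pi_0:T_0\to S_0$ be the corresponding product of projective spaces, and let $\varphi:T\to T_0$ be the induced map. Lefschetz sheaves on $T_0$ are defined in the same way. A *refinement* is a factorization $S\to S_1\to S_0$ through another model.

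By Popescu's theorem [Po], $S$ is a cofiltered limit of models. Every model is refined by one in this system, since it is of finite presentation over $B$.

Let $M\in\mathrm{DM}(T)$. A *descent* of $M$ consists of a model, motives $M_0,M_0'$ on $T_0$, a pairing
$$M_0\otimes M_0'\to\mathbf 1,$$
and an identification of its pullback with the evaluation pairing $M\otimes M^\vee\to\mathbf 1$. Descents exist by continuity, and they pull back to refinements. The pairing on $T_0$ need not be perfect. It induces a map
$$u:\rho M_0\to(\rho M_0')^\vee .$$

Call $M$ *good* if every descent of $M$ has a refinement for which $u$ factors through a decomposed complex $N\in D(T_0)$ whose perverse cohomology sheaves are Lefschetz.

**Proposition 4.1.** *If $M$ is good, then $K=\rho M$ is decomposed and every $H^m(K)$ is Lefschetz.*

*Proof.* For $L\in D(T_0)$ put
$$\varphi^\natural L=\bigl(\varphi^*(L^\vee)\bigr)^\vee .$$
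The pullback of the evaluation pairing of $L$ defines a natural map $\gamma_L:\varphi^*L\to\varphi^\natural L$. By Lemma 2.2, $\varphi^*$ is left t-exact and $\varphi^\natural$ is right t-exact. Therefore
$$H^j(\gamma_L)=0\ \text{ for }j\ne m,\quad\text{if $L$ is concentrated in perverse degree }m.\tag{4.1}$$
Indeed, the source of $H^j(\gamma_L)$ vanishes for $j<m$, and its target vanishes for $j>m$. The same definitions and conclusion apply to $\psi$.

Take a descent with a factorization of $u$,
$$\rho M_0\xrightarrow{\alpha}N\xrightarrow{\beta}(\rho M_0')^\vee,$$
as in the definition of goodness. We have $\varphi^*\rho M_0=K$ and $\varphi^\natural((\rho M'_0)^\vee)=K^{\vee\vee}=K$. Under these identifications, $\gamma\circ\varphi^*u$ is adjoint to the evaluation pairing of $K$, so it is the identity. Put $a=\varphi^*\alpha$ and $b=\varphi^\natural\beta$. By naturality of $\gamma$, the composite
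$$K\xrightarrow{a}\varphi^*N\xrightarrow{\gamma_N}\varphi^\natural N\xrightarrow{b}K\tag{4.2}$$
is the identity.

Each term $L$ in a direct sum decomposition of $N$ contributes to (4.2) an endomorphism
$$e_L:K\to\varphi^*L\xrightarrow{\gamma_L}\varphi^\natural L\to K,$$
and these endomorphisms sum to the identity. Write $N=\bigoplus_m N_m[-m]$ with $N_m$ perverse, and put $e_m=e_{N_m[-m]}$. By (4.1),
$$H^m(e_m)=\mathrm{id}_{H^m(K)}.\tag{4.3}$$

**Step 1: $K$ splits.** The map $e_m$ factors through $\varphi^\natural N_m[-m]\in D^{\le m}$, and hence through $\tau_{\le m}K\to K$. Composing with $\tau_{\le m}K\to H^m(K)[-m]$ gives a map $K\to H^m(K)[-m]$. By (4.3) it induces the identity on $H^m$. Together these maps form an isomorphism $K\to\bigoplus_mH^m(K)[-m]$.

**Step 2: $P=H^m(K)$ is decomposed.** Fix a closed immersion $i:Z\to T$, and let $q:M\to E=i_*i^*M$ be the adjunction map. The motive $E^\vee$ is supported on $Z$. By continuity we can choose the descent so that:

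* $Z$ is the preimage of a closed subscheme $Z_0\subset T_0$;
* $q^\vee:E^\vee\to M^\vee$ is the pullback of a map $q_0':E_0'\to M_0'$, with $E_0'$ supported on $Z_0$.

These properties persist under refinement. So we may assume that $u$ factors through $N$ for this descent, and we keep the notation above. Put
$$G=(\rho E_0')^\vee,\qquad t=(\rho q_0')^\vee\circ\beta:N\to G.$$
Then $G$ is supported on $Z_0$. Moreover $\varphi^\natural G=i_*i^*K$ and $\varphi^\natural t=\rho(q)\circ b$.

Since $N_m$ is decomposed, we can write $N_m=A\oplus C$, where $A$ is supported on $Z_0$ and $C$ has no nonzero quotient supported on $Z_0$. The restriction $t_C:C[-m]\to G$ of $t$ is then zero on $H^m$. It therefore factors through $\tau_{<m}G$. Since $\varphi^\natural$ is right t-exact, $H^m(\varphi^\natural t_C)=0$. Thus
$$H^m(\rho q)\circ H^m(e_{C[-m]})=0,$$
and (4.3) gives
$$H^m(\rho q)=H^m(\rho q)\circ H^m(e_{A[-m]}).\tag{4.4}$$

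The complex $\varphi^*A$ is supported on $Z$, so the image of $H^m(e_{A[-m]})$ lies in $P_Z$. Since $K$ splits, the map $H^m(\rho q):P\to H^m(i_*i^*K)$ is the surjection $P\to P^Z$ followed by a split injection. So (4.4) shows that $P_Z\to P^Z$ is surjective.

So far we have used only that $N$ is decomposed. By (M2), a descent of $M^\vee$ is a descent of $M$ with the two factors exchanged. Its map $u$ is the transpose of the original one, so it factors through $N^\vee$, which is also decomposed. The argument therefore applies to $M^\vee$, and shows that $(P^\vee)_Z\to(P^\vee)^Z$ is surjective. Dually, $P_Z\to P^Z$ is injective. Now apply Lemma 2.1(a).

**Step 3: $P$ is Lefschetz.** Put $Q=N_m$. Compose $e_m$ with the inclusion of, and the projection onto, the summand $P[-m]$ of $K$. By (4.3), this gives a factorization of $\mathrm{id}_P$ as
$$P\to\varphi^*Q\xrightarrow{\gamma_Q}\varphi^\natural Q\to P.\tag{4.5}$$

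Let $L=\pi_{0*}Q$. Proper base change gives $\pi_*\varphi^*Q\cong\psi^*L$. Poincaré duality for $\pi$ and $\pi_0$, together with proper base change, gives
$$\pi_*\varphi^\natural Q\cong\bigl(\pi_*\varphi^*(Q^\vee)(r)[2r]\bigr)^\vee\cong\bigl(\psi^*\pi_{0*}(Q^\vee)(r)[2r]\bigr)^\vee\cong\psi^\natural L.$$
Under these isomorphisms $\pi_*\gamma_Q$ becomes $\gamma_L$. Indeed, both are adjoint to the pairing defined by cup product, evaluation and the trace map, and these three operations commute with base change.

Applying $\pi_*$ to (4.5) therefore factors the identity as
$$\pi_*P\to\psi^*L\xrightarrow{\gamma_L}\psi^\natural L\to\pi_*P.\tag{4.6}$$
The first map and the composite of the last two commute with $\eta$, because they are direct images of morphisms on $T$.

Define additive functors on $D(S_0)$ by $I^j(F)=\operatorname{im}H^j(\gamma_F)$. By (4.6), the groups $H^\bullet(\pi_*P)$ form a retract of $I^\bullet(L)$, compatibly with $\eta$. So it suffices to show that $I^{r-i}$ sends $\eta^i:L\to L(i)[2i]$ to an isomorphism.

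Since $Q$ is Lefschetz, $L$ splits by Deligne's criterion. By (4.1), $I^{r-i}$ kills the summands of $L$ and of $L(i)[2i]$ that lie in perverse degrees other than $r-i$. The component of $\eta^i$ between the two remaining summands is a shift of $H^{r-i}(\eta^i)$. This is an isomorphism because $Q$ is Lefschetz. ∎

We now supply good motives. Consider the following statement.

**$(\mathrm{DT}_B)$** *For every $\pi_0:T_0\to S_0$ as above and every projective $g:W\to T_0$ with $W$ regular, the complex $g_*\mathbf Q_\ell$ is decomposed and its perverse cohomology sheaves are Lefschetz.*

For $B=\operatorname{Spec}\overline{\mathbf F}_p$, the data descend to a finite field, and the statement is [BBDG, 5.3.8, 5.4.4, 5.4.5, 5.4.10]. For $B=\operatorname{Spec}\overline{\mathbf Q}$ it is [BBDG, 6.2.5, 6.2.10]. To pass from those statements to ours, note that the Lefschetz property and the criterion of Lemma 2.1(a) can be checked after extending coefficients, and after passing to $\mathbf C$ and analytifying. The splitting then follows from Deligne's criterion applied to $g$.

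For $B=\operatorname{Spec}\mathbf Z_{(p)}^{\rm sh}$, the statement $(\mathrm{DT}_B)$ is part of the hypothesis of Theorem C.

**Proposition 4.2.** *Assume $(\mathrm{DT}_B)$. Then every pure motive $M$ on $T$ is good.*

*Proof.* Given a descent, refine it so that $M_0$ and $M_0'$ lie in $\mathrm{DM}_{\le0}(T_0)$. The weight structure (M4) is available on $T_0$.

The dual of a generator $h_!\mathbf 1_U(n)[2n-m]$ is $h_*h^!\mathbf 1_{T_0}(-n)[-2n+m]$. This has weights $\ge0$, since $T_0$ is regular. Hence $(M_0')^\vee$ has weights $\ge0$.

Choose a triangle $F\to M_0\to F'$ with $F$ of weights $\le-1$ and $F'$ of weights $\ge0$. Then $F'$ is an extension of $F[1]$ by $M_0$, so it lies in the heart. The map $M_0\to(M_0')^\vee$ vanishes on $F$ for weight reasons, so it factors through $F'$. It therefore factors through a finite sum of motives $g_*\mathbf 1_W(n)[2n]$, with $g$ projective and $W$ regular. Take $N$ to be the realization of this sum. ∎

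**Corollary 4.3.** *Assume $(\mathrm{DT}_B)$. Let $g:W\to T$ be projective, with $W$ integral. Then $g_*\mathrm{IC}_W$ is decomposed and its perverse cohomology sheaves are Lefschetz.*

*Proof.* Embed $W$ over $T$ as a closed subscheme of $T'=\mathbf P^n_T$. Let $\mathrm{pr}:T'\to T$ be the projection. Let $U$ be the regular locus of $W$, put $V=T'\setminus(W\setminus U)$, and let $\iota:U\to V$ be the closed immersion.

By (3.1), $\iota_*\mathbf 1_U$ is pure. By Lemma 3.1 it extends to a pure motive $M$ on $T'$. By Propositions 4.1 and 4.2, applied on $T'$, the complex $\rho M$ is decomposed. Its restriction to $V$ is $\iota_*\mathbf Q_\ell$. So by Lemma 2.1(c), a shift of $\mathrm{IC}_W$ is a summand of $\rho M$.

Hence a shift of $g_*\mathrm{IC}_W$ is a summand of $\rho(\mathrm{pr}_*M)$. The motive $\mathrm{pr}_*M$ is pure by (3.1). Apply the two propositions on $T$, and pass to the summand. ∎

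## 5. Proofs of Theorems A and C

For $y\in Y$, let $\widehat Y$ be the spectrum of the completed strict henselization of $\mathcal O_{Y,y}$. Let $\kappa$ be its residue field, which is separably closed. A hat will denote base change to $\widehat Y$.

By excellence, the morphisms $\widehat Y\to Y$ are regular. They are jointly surjective as $y$ varies. By (S3), relative hard Lefschetz and the criterion of Lemma 2.1(a) can be checked after these base changes.

By Cohen's structure theorem, $\widehat Y$ is a closed subscheme of a local scheme $S$ that has a regular morphism to one of our bases $B$:

* If $\widehat Y$ lies over a field, take $S=\operatorname{Spec}\kappa[[x_1,\dots,x_n]]$. Take $B$ to be the spectrum of the algebraic closure of the prime field inside $\kappa$.
* If $\kappa$ has characteristic $p$, we may take $S=\operatorname{Spec}\Lambda[[x_1,\dots,x_n]]$, where $\Lambda$ is a Cohen ring of $\kappa$. Take $B=\operatorname{Spec}\mathbf Z_{(p)}^{\rm sh}$.

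Theorem A needs only the first case. So $(\mathrm{DT}_B)$ is available in both theorems, and we prove them together.

**The projective case.** Let $g:W\to X$ and $f:X\to Y$ be projective, with $W$ integral. We claim that each $P=H^m(g_*\mathrm{IC}_W)$ is decomposed and satisfies relative hard Lefschetz for $f$.

It suffices to check this over each $\widehat Y$. A positive power of the given ample bundle embeds $\widehat X$ in some $T=\mathbf P^r_S$. Passing to this power only multiplies $\eta$ by a nonzero integer. The pullback of $\mathrm{IC}_W$ is the direct sum of the intersection complexes of the irreducible components of $\widehat W$. The dimension function of $\widehat Y$ differs by a constant from the restriction of the codimension normalization of $S$. So the claim follows from Corollary 4.3.

Now apply the claim to the morphisms $\mathrm{id}_W$ and $g$. It gives relative hard Lefschetz for $g$ and $\mathrm{IC}_W$, so $g_*\mathrm{IC}_W$ splits by Deligne's criterion. Applied to $g$ and $\mathrm{id}_X$, the claim shows that the perverse cohomology sheaves of $g_*\mathrm{IC}_W$ are decomposed. Thus $g_*\mathrm{IC}_W$ is decomposed for every projective $g$ with integral source.

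**The proper case.** Let $g:W\to X$ be proper, with $W$ integral. Chow's lemma gives a projective birational morphism $h:W'\to W$, with $W'$ integral, such that $gh$ is projective. The complex $h_*\mathrm{IC}_{W'}$ is decomposed, and it agrees with $\mathrm{IC}_W$ on a dense open set. By Lemma 2.1(c), it contains $\mathrm{IC}_W$ as a summand.

So in the definition of $\mathcal G(X)$ we may require $g$ to be projective. By Lemma 2.1(b), every object of $\mathcal G(X)$ is decomposed. The same holds on $Y$, and $f_*\mathcal G(X)\subset\mathcal G(Y)$. This proves (1).

A perverse object of $\mathcal G(X)$ is a summand of a finite sum of sheaves $H^m(g_*\mathrm{IC}_W)(n)$ with $g$ projective. So the claim above proves (2). ∎

## 6. Proof of Theorem B

Let $B=\operatorname{Spec}\mathbf Z_{(p)}^{\rm sh}$. We do not assume $(\mathrm{DT}_B)$.

**Lemma 6.1.** *Let $g:X_0\to S_0$ be a projective morphism of $B$-schemes of finite type, with $X_0$ connected and smooth over $B$. Then $L=g_*\mathrm{IC}_{X_0}$ is decomposed and satisfies relative hard Lefschetz.*

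*Proof.* Let $\Phi$ be the vanishing cycle functor over $B$. Smoothness of $X_0$ and properness of $g$ give $\Phi(L)=0$. By a theorem of Gabber, $\Phi[-1]$ is perverse t-exact [Il, Corollaire 4.6]. So $\Phi$ kills every subquotient of every $H^m(L)$.

If $Q$ is a perverse sheaf supported on the special fibre, then $\Phi(Q)[-1]=Q$. Hence no $H^m(L)$ has a nonzero subquotient supported on the special fibre.

Consider the Lefschetz maps, and the maps $P_Z\to P^Z$ for $P=H^m(L)$. Their kernels and cokernels are subquotients of twists of the $H^m(L)$. They vanish on the generic fibre by Theorem A. So they are zero. Conclude by Deligne's criterion and Lemma 2.1(a). ∎

The next lemma descends regular parameters to a model, as in [Mu, §5] and [Ya, §2.2].

**Lemma 6.2.** *Let $S=\operatorname{Spec}\Lambda[[x_1,\dots,x_n]]$ as in §5. Let $X\subset T=\mathbf P^r_S$ be a connected regular closed subscheme, flat over $B$, with $X\otimes\mathbf F_p$ regular. Suppose $X$ is the pullback of a closed subscheme $X_0\subset T_0$ for some model. Then $X_0$ becomes smooth over $B$ after a refinement.*

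*Proof.* Let $c$ be the codimension of $X$ in $T$. The ideal of $X$ is generated by $c$ elements on each member of a finite affine cover of $T$. After a refinement, the same holds for $X_0\subset T_0$.

Let $s_0\in S_0$ be the image of the closed point $s\in S$. Any point $x_0\in X_0$ above $s_0$ is the image of a point $x\in X$ above $s$. Let $f_1,\dots,f_c$ generate the ideal of $X_0$ at $x_0$.

The ring $\mathcal O_{T,x}/(p,f_1,\dots,f_c)$ is regular of dimension $\dim\mathcal O_{T,x}-c-1$. So $p,f_1,\dots,f_c$ are linearly independent in $\mathfrak m_x/\mathfrak m_x^2$. They are therefore linearly independent in $\mathfrak m_{x_0}/\mathfrak m_{x_0}^2$. Hence, at $x_0$, the scheme $X_0$ is flat over $B$ with regular special fibre. Since $\overline{\mathbf F}_p$ is perfect, $X_0$ is smooth over $B$ at $x_0$.

The non-smooth locus of $X_0\to B$ thus has closed image in $S_0$ that misses $s_0$. Replace $S_0$ by an affine neighbourhood of $s_0$ that avoids this image. The map from $S$ factors through this neighbourhood because $S$ is local. ∎

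*Proof of Theorem B.* By Deligne's criterion and Lemma 2.1(a), it suffices to prove the theorem after base change to each $\widehat Y$. In residue characteristic zero, Theorem A applies.

In residue characteristic $p$, choose $S$ as in Lemma 6.2. Embed $\widehat X$ in $T=\mathbf P^r_S$ by a power of the ample bundle. Since $\widehat X\to X$ is regular, each connected component $\iota:X'\to T$ of $\widehat X$ satisfies the hypotheses of Lemma 6.2.

Put $M=\iota_*\mathbf 1$. By continuity and Lemma 6.2, any descent of $M$ can be refined so that $M_0\cong\iota_{0*}\mathbf 1_{X_0}$, with $\iota_0:X_0\to T_0$ a closed immersion and $X_0$ smooth over $B$. Take $N=\rho M_0$, through which $u$ trivially factors. This complex is decomposed, and its perverse cohomology sheaves are Lefschetz by Lemma 6.1. So $M$ is good.

In the same way $\pi_*M$ is good on $S$. Here we take $N=(\pi_0\iota_0)_*\mathbf Q_\ell$, which is decomposed by Lemma 6.1. The Lefschetz condition is automatic when $r=0$.

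Proposition 4.1 applied to $M$ gives relative hard Lefschetz. Applied to $\pi_*M$, it gives the decomposition. ∎

## 7. Local invariant cycles

As in [BBDG, 6.2.9], the decomposition theorem has the following consequence.

**Corollary 7.1.** *Let $f:X\to Y$ be as in Theorem A with $X$ regular, or as in Theorem B. Let $j:U\to Y$ be a connected regular open subscheme on which all the sheaves $R^nf_*\mathbf Q_\ell$ are lisse. Then for every geometric point $\bar y$ of $Y$ and every $n$, the specialization map*
$$H^n_{\text{ét}}(X_{\bar y},\mathbf Q_\ell)\longrightarrow\Gamma\bigl(Y_{(\bar y)}\times_YU,\ R^nf_*\mathbf Q_\ell\bigr)$$
*is surjective. Here $Y_{(\bar y)}$ is the strict localization.*

*Proof.* Decompose $f_*\mathbf Q_\ell$ into shifted intersection complexes. Each summand has lisse cohomology sheaves on $U$. So it either vanishes on $U$, or is a shift of $j_{!*}(\mathcal L[d])$, where $\mathcal L$ is lisse on $U$ and $d$ is the value of $\delta$ at the generic point of $U$.

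The ordinary cohomology sheaf of $j_{!*}(\mathcal L[d])$ in degree $-d$ is $R^0j_*\mathcal L$. Hence
$$R^nf_*\mathbf Q_\ell\to R^0j_*\,j^*R^nf_*\mathbf Q_\ell$$
is split surjective. Take stalks and use proper base change. ∎

## References

[BBDG] A. Beilinson, J. Bernstein, P. Deligne, O. Gabber, *Faisceaux pervers*, Astérisque 100, 2nd ed., 2018.

[BH] B. Bhatt, D. Hansen, *The six functors for Zariski-constructible sheaves in rigid geometry*, Compos. Math. 158 (2022), 437–482.

[Bo1] M. Bondarko, *Weights for relative motives: relation with mixed complexes of sheaves*, IMRN (2014); arXiv:1007.4543.

[Bo2] M. Bondarko, *Mixed motivic sheaves (and weights for them) exist if 'ordinary' mixed motives do*, Compos. Math. 151 (2015); arXiv:1105.0420.

[Ci] D.-C. Cisinski, *Cohomological methods in intersection theory*, in Lecture Notes in Math. 2292, Springer, 2021; arXiv:1905.03478.

[CD1] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

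[CD2] D.-C. Cisinski, F. Déglise, *Étale motives*, Compos. Math. 152 (2016), 556–666.

[De1] P. Deligne, *Décompositions dans la catégorie dérivée*, Proc. Sympos. Pure Math. 55, part 1 (1994), 115–128.

[De2] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980), 137–252.

[Fa] L. Fargues, *Filtration de monodromie et cycles évanescents formels*, Invent. Math. 177 (2009), 281–305.

[Ga] O. Gabber, *Notes on some t-structures*, in Geometric aspects of Dwork theory II, de Gruyter, 2004, 711–734.

[He] D. Hébert, *Structure de poids à la Bondarko sur les motifs de Beilinson*, Compos. Math. 147 (2011), 1447–1462.

[Il] L. Illusie, *Autour du théorème de monodromie locale*, Astérisque 223 (1994), 9–57.

[ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364, 2014.

[It] T. Ito, *Weight-monodromy conjecture over equal characteristic local fields*, Amer. J. Math. 127 (2005), 647–658.

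[Mu] T. Murayama, *Finiteness of associated primes for local cohomology modules of excellent locally unramified regular rings of finite Krull dimension*, arXiv:2506.17875.

[Po] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986), 85–115.

[Ya] J. Yang, *Projective decomposition and intersection cohomology of rigid spaces*, arXiv:2610.25321.
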